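# The Pinching Problem for Symmetric Spaces of Rank Two

Claude

*Autonomous unpublished manuscript*

**Abstract:** We determine which irreducible rank two symmetric spaces of noncompact type satisfy a curvature pinching theorem for complete manifolds, with no bound on diameter, volume or injectivity radius. They are the spaces of $Sp(2,n)$, $SO^*(10)$, $E_{6(-14)}$ and $G_2(\mathbf C)$. For these we flatten a Cartan connection by iterating a homotopy formula in the sup norm. For all the others we construct almost symmetric metrics which are not even quasi-isometric to the model.

**Contents**

1. The initial connection
2. A vanishing theorem
3. The homotopy formula
4. The iteration argument
5. Quasi-isometries and the first examples
6. Deformations in horospherical coordinates

**Introduction.** Let $X$ be an irreducible symmetric space of noncompact type, with isometry algebra $\mathfrak g=\mathfrak k\oplus\mathfrak p$ and curvature tensor $R_X$. A connected Riemannian manifold $(M,g)$ is *$\epsilon$-pinched* if for each $x\in M$ there is a linear isometry $u$ of $\mathfrak p$ onto $T_xM$ with
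$$|u^*R_x-R_X|\le\epsilon. \tag{0.1}$$
We call $X$ *stable* if for each $c>1$ there is an $\epsilon>0$ such that every complete $\epsilon$-pinched $(M,g)$ carries a metric $g'$, locally isometric to $X$, with
$$c^{-1}g\le g'\le c\,g. \tag{0.2}$$
Then $M$ is diffeomorphic to a quotient $\Gamma\backslash X$. The pinching problem is to decide whether $X$ is stable. Its difficulty is that $\epsilon$ may depend only on $X$ and $c$.

We solve this problem when $X$ has rank two.

**Theorem 0.1.** *The space $X$ is stable if $\mathfrak g$ is one of*
$$\mathfrak{sp}(2,n)\ (n\ge2),\qquad \mathfrak{so}^*(10),\qquad \mathfrak e_{6(-14)},\qquad \mathfrak g_2(\mathbf C).$$

**Theorem 0.2.** *Let $\mathfrak g$ be one of*
$$\mathfrak{sl}_3(\mathbf R),\ \ \mathfrak{sl}_3(\mathbf C),\ \ \mathfrak{sl}_3(\mathbf H),\ \ \mathfrak e_{6(-26)},\ \ \mathfrak{so}_5(\mathbf C),\ \ \mathfrak g_{2(2)},\ \ \mathfrak{so}(2,n),\ \ \mathfrak{su}(2,n)\quad(n\ge3).$$
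*For every $\epsilon>0$ there is a complete $\epsilon$-pinched manifold which is diffeomorphic to $X$ but not quasi-isometric to $X$. In particular, $X$ is not stable.*

Recall that $\mathfrak{sp}_4(\mathbf R)\cong\mathfrak{so}(2,3)$, $\mathfrak{su}(2,2)\cong\mathfrak{so}(2,4)$ and $\mathfrak{so}^*(8)\cong\mathfrak{so}(2,6)$. Thus the two lists contain every simple Lie algebra of real rank two [11].

To prove Theorem 0.1 we pass from the metric to a $\mathfrak g$-valued Cartan connection $\omega$ with small curvature,
$$\Omega=d\omega+\tfrac12[\omega\wedge\omega],\qquad D_\omega\Omega=0,\qquad D_\omega=d+[\omega\wedge\cdot\,]. \tag{0.3}$$
The main tool is a homotopy formula for 2-forms on the model,
$$f=DPf+QDf+Sf. \tag{0.4}$$
Here $P,Q,S$ are convolutions with compactly supported kernels, and $S$ is as small as we please in the sup norm. Because the supports are compact, $P$ can be carried over to the frame bundle of $M$. The Bianchi identity removes the $Q$ term up to a quadratic error, so the curvature of $\omega-P\Omega$ is roughly $S\Omega+O(\|\Omega\|^2)$. We then smooth and repeat.

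Section 1 produces $\omega$. Section 2 proves a vanishing theorem for modules with bounded matrix coefficients, and this is where the list in Theorem 0.1 arises. We deduce (0.4) in section 3 and carry out the iteration in section 4. The examples for Theorem 0.2 occupy sections 5 and 6.

The problem has the following background. Min-Oo and Ruh proved pinching theorems, in terms of Cartan connections, for models of compact type [18] and of noncompact type [19]; see also [17]. In the noncompact case $M$ is closed, and the constant depends on a bound for its diameter. Gromov and Thurston [9] showed that the constant cannot be uniform for real hyperbolic space of dimension at least four. General stability questions of this kind are discussed by Gromov in [8]. Bamler [2] proved stability under the Ricci flow in higher rank, for metrics already known to be uniformly close to a locally symmetric one. Biquard and Mazzeo [3] constructed Einstein deformations of reducible spaces of rank two.

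Rank two is a borderline case. The general vanishing theorems, such as those of [4, V.3] and [1], hold in degrees below the rank, while the curvature has degree two. We have found in the literature neither a pinching theorem free of size conditions nor a counterexample for an irreducible space of rank two.

The manifolds of Theorem 0.2 are contractible. For the models listed there, the problem restricted to closed manifolds is not addressed in this paper.

## 1. The initial connection

We give $\mathfrak g$ the inner product defined by the Killing form and the Cartan involution, so that $X$ has $\mathrm{Ric}=-\frac12g$. Let $\hat G=\mathrm{Aut}\,\mathfrak g$ be the isometry group of $X$ and $\hat K$ the isotropy group. Let $G,K$ be their identity components. By Cartan's theorem, $\hat K$ is the stabilizer of $R_X$ in $O(\mathfrak p)$.

A $\mathfrak g$-valued form $f$ on a principal $\hat K$-bundle $\mathcal F\to M$ is *equivariant* if $R_k^*f=k^{-1}f$. Let $\omega$ be a $\mathfrak g$-valued 1-form which is an isomorphism on each tangent space, and put $\hat\xi=\omega^{-1}(\xi)$ for $\xi\in\mathfrak g$. Using these vector fields we regard $\mathfrak g$-valued $q$-forms as functions with values in $W_q=\Lambda^q\mathfrak g^*\otimes\mathfrak g$. We set
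$$\partial f=(\xi\mapsto\hat\xi f),\qquad \|f\|_0=\sup|f|,\qquad \|f\|_1=\|f\|_0+\|\partial f\|_0. \tag{1.1}$$

Let $(M,g)$ be complete and $\epsilon$-pinched, with $\epsilon\le1$. We first smooth the metric. By Shi [20], the equation
$$\partial_tg=-2E,\qquad E=\mathrm{Ric}+\tfrac12g,$$
has a complete solution with bounded curvature on an interval $[0,T]$. All covariant derivatives of the curvature of $g_1=g(T)$ are bounded. Both $T$ and the bounds depend only on $X$. Since $\partial_tE=\Delta_LE-E$, where $\Delta_L$ is the Lichnerowicz Laplacian, the maximum principle gives $|E|\le C\epsilon$. Hence
$$e^{-C\epsilon}g\le g_1\le e^{C\epsilon}g. \tag{1.2}$$

We claim that $g_1$ is $\epsilon'$-pinched and satisfies $|\nabla R|+|\nabla^2R|\le\epsilon'$, where $\epsilon'\to0$ with $\epsilon$. Take any sequence of pointed manifolds with $\epsilon\to0$. Pull the metrics $g$ back by the exponential map, and use harmonic coordinates on a ball of fixed size [14]. A subsequence converges in $C^1$ to a metric $g_\infty$. In these coordinates
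$$g^{ab}\partial_a\partial_bg_{ij}=-2\,\mathrm{Ric}_{ij}+\mathcal Q_{ij}(g,\partial g),$$
and the right side converges uniformly. So the convergence holds in $W^{2,p}_{loc}$ for all $p<\infty$, and $g_\infty$ is a smooth Einstein metric which is $0$-pinched.

For Einstein metrics Lichnerowicz's formula reads $\frac12\Delta|R|^2=|\nabla R|^2+c_3(R)$, with $c_3$ an invariant cubic polynomial. Applying it to $X$ gives $c_3(R_X)=0$. Hence $\nabla R=0$ for $g_\infty$, as observed in [21]. The pulled back metrics $g_1$ converge uniformly to $g_\infty$ by (1.2). By Shi's bounds, a subsequence also converges smoothly near the base point, in the Cheeger–Gromov sense. The limit is isometric to $g_\infty$, and the claim follows.

Let $\bar R$ be the nearest point projection of the curvature of $g_1$ to the $O(\mathfrak p)$-orbit of $R_X$. The $g_1$-orthonormal frames $u$ with $u^*\bar R=R_X$ form a principal $\hat K$-bundle $\mathcal F$. On it we split the Levi-Civita form as $\gamma+b$, according to $\mathfrak{so}(\mathfrak p)=\mathfrak k\oplus\mathfrak k^\perp$. Then $\nabla\bar R=b\cdot R_X$, and this determines $b$. So $b$ and its first derivatives are $O(\epsilon')$.

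Let $\theta$ be the solder form, and put $\omega_0=\theta+\gamma$. Since $R_X(\xi,\zeta)=-\mathrm{ad}[\xi,\zeta]$, the structure equations give
$$\Omega_0=-b\wedge\theta+\mathrm{pr}_{\mathfrak k}\big(R-R_X-\tfrac12[b\wedge b]\big).$$
This proves the following.

**Lemma 1.1.** *Let $\delta>0$, and let $\epsilon=\epsilon(X,\delta)$ be small enough. For every complete $\epsilon$-pinched $(M,g)$, the metric $g_1$ satisfies $e^{-\delta}g\le g_1\le e^\delta g$, the metric $|\omega_0|^2$ on $\mathcal F$ is complete, and $\|\Omega_0\|_1\le\delta$.*

## 2. A vanishing theorem

In sections 2, 3 and 4, $\mathfrak g$ is one of the algebras of Theorem 0.1.

**Lemma 2.1.** *Let $\pi$ be an irreducible $(\mathfrak g,K)$-module whose matrix coefficients are bounded on $G$. Then $H^q(\mathfrak g;\pi\otimes\mathfrak g)=0$ for $q\le2$.*

The Hochschild–Serre spectral sequence [12] has $E_2=H^*(\mathfrak g,\mathfrak k;\pi\otimes\mathfrak g)\otimes H^*(\mathfrak k)$. So it suffices to treat $H^q(\mathfrak g,\mathfrak k;\pi\otimes F)$, where $F$ is a simple ideal of $\mathfrak g_{\mathbf C}$. Let $\Lambda$ be its highest root.

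Fix a maximal abelian $\mathfrak a\subset\mathfrak p$ and compatible positive systems. Let $\rho$ be the half sum of the positive roots of $\mathfrak g_{\mathbf C}$. For linear forms on $\mathfrak a$, we write $\lambda\le\lambda'$ if this inequality holds on the positive chamber.

In this section $P=M_PA_PN_P$ denotes a standard parabolic subgroup, possibly $G$. We write $X_P$ for the symmetric space of $M_P$, and $I(P,\sigma,\nu)$ for normalized induction. We use three known facts.

**(a)** (The Langlands classification, applied to the contragredient; [4, IV.4], [16, 7.23, 8.54, 8.61].) Each irreducible $\pi$ embeds in some $I=I(P,\sigma,-\nu)$, with $\sigma$ irreducible and tempered and $\mathrm{Re}\,\nu$ strictly dominant for $P$. Extend $\mathrm{Re}\,\nu$ by zero on $\mathfrak a_P^\perp$. The resulting form $\lambda(\pi)$ depends only on $\pi$, and every composition factor $\pi'$ of $I$ has $\lambda(\pi')\le\lambda(\pi)$. For $H$ in the open chamber $\mathfrak a_P^+$, some matrix coefficient of the contragredient of $\pi$ is asymptotic along $\exp tH$ to a nonzero multiple of $e^{t(\nu-\rho)(H)}$.

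**(b)** ([4, III.3.3].) Suppose $H^q(\mathfrak g,\mathfrak k;I\otimes F)\ne0$. Then there is an element $w$ of the Weyl group of $\mathfrak g_{\mathbf C}$, of length $l(w)$, with the following properties. The weight $\mu=w(\Lambda+\rho)-\rho$ equals $\nu-\rho$ on $\mathfrak a_P$. It gives the highest weight of a finite dimensional $\mathfrak m_P$-module $E_\mu$, and
$$H^j(\mathfrak m_P,\mathfrak k\cap\mathfrak m_P;\sigma\otimes E_\mu)\neq0\quad\text{for some } j\le q-l(w). \tag{2.1}$$

**(c)** ([4, III.5.1].) Since $\sigma$ is tempered, (2.1) forces $2j\ge\dim X_P-\operatorname{rank}X_P$.

If $\pi$ has bounded coefficients, (a) gives $\mathrm{Re}\,\nu\le\rho$ on $\mathfrak a_P^+$. Let $H\in\mathfrak a$ be dominant. Its projection $H_P$ to $\mathfrak a_P$ is its average over the Weyl group of $M_P$, and lies in the closure of $\mathfrak a_P^+$. Hence $\lambda(\pi)(H)\le\rho(H_P)\le\rho(H)$.

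It is therefore enough to prove the vanishing for all $\pi$ with $\lambda(\pi)\le\rho$. As in [4, V.3], suppose it fails, and choose such a $\pi$ with cohomology in the least possible degree $q\le2$. By (a), $I/\pi$ has no cohomology in degree $q-1$. So $H^q(\mathfrak g,\mathfrak k;I\otimes F)\neq0$, and (b) gives
$$l(w)+j\le2,\qquad \mu\le0\ \text{ on }\ \mathfrak a_P^+. \tag{2.2}$$
The case $P=G$ is excluded by (c), since $\dim X\ge14$.

Write $\mu|_{\mathfrak a}=(\mu_1,\mu_2)$ in the basis of simple restricted roots. If $P$ is maximal, (2.2) says that the corresponding coordinate is $\le0$. If $P$ is minimal, both are. The coordinates of $\Lambda$ are positive, and $\Lambda-\mu$ is a combination of the simple roots which occur in $w$. So $l(w)\ge1$ in the maximal case. In the minimal case $w$ is a product of two simple reflections, one lying over each simple restricted root.

For the first three types we read off the following data from the Satake diagrams [11]. The numbering is Bourbaki's, and the $\varpi_i$ are the fundamental weights.

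| $\mathfrak g$ | $\dim X_P$, $P$ maximal | roots over one restricted root | roots over the other | $\Lambda$ |
|---|---|---|---|---|
| $\mathfrak{sp}(2,n)$ | $5,\ 4n-4$ | $\alpha_2$ | $\alpha_4$ | $2\varpi_1$ |
| $\mathfrak{so}^*(10)$ | $5,\ 6$ | $\alpha_4,\alpha_5$ | $\alpha_2$ | $\varpi_2$ |
| $\mathfrak e_{6(-14)}$ | $7,\ 10$ | $\alpha_1,\alpha_6$ | $\alpha_2$ | $\varpi_2$ |

If $P$ is maximal, (c) gives $j\ge2$, which contradicts (2.2). If $P$ is minimal, the two reflections in $w$ belong to orthogonal roots. In each row the roots of the third column are orthogonal to $\Lambda$, and their coefficients in $\Lambda$ add up to 2. So the corresponding coordinate of $\mu$ is $2-1=1$, again a contradiction.

Finally let $\mathfrak g=\mathfrak g_2(\mathbf C)$, so that $\mathfrak g_{\mathbf C}=\mathfrak g_2\oplus\mathfrak g_2$. Let $\alpha,\beta$ be the short and the long simple root of $F$, and mark reflections in the other ideal by a bar. On $\mathfrak a$ we have $\Lambda=(3,2)$ and $\rho=(10,6)$. The relevant values of $\mu$ are
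$$s_\alpha,\ \bar s_\alpha:\ (2,2),\qquad \bar s_\beta:\ (3,1),\qquad s_\beta:\ (3,0),$$
$$s_\alpha\bar s_\beta:\ (2,1),\quad \bar s_\alpha s_\beta,\ \bar s_\beta\bar s_\alpha:\ (2,0),\quad \bar s_\alpha\bar s_\beta:\ (-1,1),\quad s_\beta s_\alpha:\ (2,-1),\quad s_\alpha s_\beta:\ (-4,0).$$

If $P$ is minimal, only $s_\alpha s_\beta$ satisfies (2.2). Then $\nu=(6,6)$ and $\langle\nu,\alpha^\vee\rangle=-6$, so $\nu$ is not dominant.

If $P$ is maximal, $X_P$ is hyperbolic 3-space and $j\ge1$. Hence $w=s_\beta$, and $E_\mu=S^6\mathbf C^2$ is a holomorphic representation of $\mathfrak{sl}_2(\mathbf C)\subset\mathfrak m_P$. The antiholomorphic Casimir element vanishes on $E_\mu$, and the holomorphic one does not. By (2.1) and Wigner's lemma [4, I.4.1], the same is true on $\sigma$. But in a unitary representation these two elements are adjoint to each other. This contradiction proves the lemma.

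## 3. The homotopy formula

We use the notation (1.1) on $G$, with its left invariant Maurer–Cartan form $\omega_G$. Let $V$ be the Fréchet space of smooth functions on $G$ all of whose left invariant derivatives, including the function itself, are bounded. Put $\mathcal C^q=V\otimes W_q$. With $D=D_{\omega_G}$, this is the standard complex for $H^*(\mathfrak g;V\otimes\mathfrak g)$.

A *convolution* is an operator
$$Tf(x)=\int_G t(y)f(xy)\,dy,$$
where $t$ is a matrix of compactly supported distributions. We call it *smoothing* if $t$ is smooth. It then maps $L^\infty$ continuously into $\mathcal C^*$, and we write $|T|$ for its norm on $L^\infty$. The smoothing convolutions form a two-sided ideal among all convolutions, and $D$ is a convolution.

Let $\Phi_\xi$ be right translation by $\exp\xi$, and put $U_\xi f=e^{\mathrm{ad}\,\xi}\Phi_\xi^*f$. This operator commutes with $D$. Cartan's formula gives $\frac d{ds}U_{s\xi}=U_{s\xi}(D\iota_\xi+\iota_\xi D)$. So for any compactly supported probability measure $m$ on $\mathfrak g$,
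$$\int U_\xi\,dm=I+DH+HD,\qquad H=\int\!\!\int_0^1U_{s\xi}\,\iota_\xi\,ds\,dm. \tag{3.1}$$
We use two cases of the operator on the left. If $m$ lies on $\mathfrak k$ and $\exp_*m$ is Haar measure, we get the average $A$ over $K$. If $m=\phi(\xi)d\xi$, with $\phi$ smooth, radial and supported in a small ball, we get a smoothing convolution $\Sigma$ with $|\Sigma|\le2$. This is de Rham's regularization.

**Lemma 3.1.** *For $q\le2$ and $\eta>0$ there are convolutions $P:\mathcal C^q\to\mathcal C^{q-1}$ and $Q:\mathcal C^{q+1}\to\mathcal C^q$ such that $S=I-DP-QD$ is smoothing and $|S|\le\eta$.*

We argue by induction, starting from the empty case $q=-1$. Let $P',Q',S'$ be such operators in degree $q-1$.

We first show that every closed $f\in\mathcal C^q$ is exact. Take $|S'|\le1/2$. Since $S'$ is smoothing, the Neumann series for $(I-S')^{-1}$ converges on $\mathcal C^{q-1}$. Put
$$\Pi=I-D(I-S')^{-1}Q'.$$
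We have $Q'D=I-S'-DP'$, and $S'$ preserves closed forms. Therefore
$$\Pi D=D(I-S')^{-1}DP'=0. \tag{3.2}$$

The form $h=A\Pi f$ is cohomologous to $f$. Let $Z$ be the center of the enveloping algebra, acting on the components of forms. It commutes with all convolutions, and hence with $A\Pi$. Let $z$ belong to the annihilator of $\mathfrak g^*$ in $Z$, which is an ideal of finite codimension. By Wigner's lemma $z$ acts as zero on $H^*(\mathfrak g;V\otimes\mathfrak g)$. So $zf$ is exact, and (3.2) gives
$$zh=A\Pi zf=0.$$

Thus the components of $h$ are $Z$-finite and right $K$-finite. By Harish-Chandra's theorems [16, Ch. VIII, X], they generate a $(\mathfrak g,K)$-module $V_0\subset V_{\mathbf C}$ of finite length. Its uniform closure is invariant under right translation, and the closed invariant subspaces of this closure correspond to the submodules of $V_0$. Translations are isometric in the sup norm. So each composition factor of $V_0$ comes from an isometric Banach representation, and has bounded coefficients. Lemma 2.1 gives $H^q(\mathfrak g;V_0\otimes\mathfrak g)=0$. Hence $h$ is exact, and so is $f$.

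We now apply the open mapping theorem to $D$, as a map of $\mathcal C^{q-1}$ onto the closed forms. It gives a constant $C$ with the following property: if $f\in L^\infty$ and $Df=0$ weakly, then $\Sigma f=Du$ with $u\in\mathcal C^{q-1}$ and $\|u\|_0\le C\|f\|_{L^\infty}$.

Choose $P',Q',S'$ anew, and put $T=\Sigma(I-DQ')\Sigma$. By (3.1), $T=I-DP-Q_1D$ for certain convolutions $P,Q_1$. For $f$ as above,
$$Tf=\Sigma(D-DQ'D)u=\Sigma DS'u.$$
Hence
$$\|Tf\|_0\le\eta'\|f\|_{L^\infty},\qquad \eta'=C\,|\Sigma D|\,|S'|, \tag{3.3}$$
and $\eta'$ can be made arbitrarily small.

Each row of the kernel of $T$ is an element of $L^1(G,W_q^*)$. The weakly closed bounded forms are exactly the annihilator of the subspace $D^tC_c^\infty$ of $L^1$, where $D^t$ is the transpose. By (3.3) and the Hahn–Banach theorem, each row has distance at most $\eta'$ from this subspace. So, if $\eta'$ is small enough, there is a smoothing convolution $Q_2$ with $|T-Q_2D|\le\eta$. Taking $Q=Q_1+Q_2$ completes the induction.

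For $q=2$ we apply one more $\Sigma$, with $\phi$ supported in a ball of small radius $r$. This gives
$$\Sigma=D(\Sigma P)+(\Sigma Q)D+\Sigma S.$$
Moreover $|(f-\Sigma f)(e)|$ is at most $Cr$ times the $C^1$ norm of $f$ near $e$. After renaming the operators we obtain the form of (0.4) that we need.

**Lemma 3.2.** *For each $\eta>0$ there are smoothing convolutions $P,Q$, with kernels supported in the interior of a compact neighborhood $B$ of $e$, such that every 2-form $f$ of class $C^1$ on $G$ satisfies*
$$|(f-DPf-QDf)(e)|\le\eta\,\sup_B\,(|f|+|\partial f|).$$

## 4. The iteration argument

Let $\mathcal F$ and $\omega_0$ be as in Lemma 1.1. We call a smooth equivariant 1-form $\omega$ *admissible* if $|\omega|$ lies between two positive multiples of $|\omega_0|$. Its fields $\hat\xi$ are then complete, and $\Phi_\xi$ now denotes the time one flow of $\hat\xi$. We define $U_\xi$ and $\Sigma$ on $\mathcal F$ by the formulas of section 3, with a fixed $\phi$. As $\phi$ is radial, $\Sigma$ preserves equivariance.

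Fix an admissible $\omega$ with $\delta=\|\Omega\|_1$ small. In the estimates below $\xi$ ranges over a bounded set, and the constants depend only on this set and on $X$.

The Lie derivative of $\omega$ along $\hat\xi$ is $\iota_{\hat\xi}\Omega-[\xi,\omega]$. So $\Phi_\xi^*\omega=J_\xi\,\omega$, where
$$\frac d{dt}J_{t\xi}(p)=\big(-\mathrm{ad}\,\xi+\Omega_{\Phi_{t\xi}p}(\xi,\cdot)\big)J_{t\xi}(p),\qquad J_0=I. \tag{4.1}$$
Gronwall's inequality, applied to (4.1) and to its derivative in $p$, gives
$$\|J_\xi-e^{-\mathrm{ad}\,\xi}\|_1=O(\delta). \tag{4.2}$$
In the frame $\omega$, the differential of $\xi\mapsto\Phi_\xi p$ is
$$L_\xi=\int_0^1J_\xi J_{t\xi}^{-1}dt=\int_0^1e^{-t\,\mathrm{ad}\,\xi}dt+O(\delta). \tag{4.3}$$
It is invertible on the support of $\phi$. Differentiating (4.1) in $\xi$ shows that $J_\xi$ and $L_\xi$ have bounded first derivatives in $\xi$.

The derivative of $f(\Phi_\xi p)$ along $\hat\zeta$ equals its derivative in $\xi$ in the direction $L_\xi^{-1}J_\xi\zeta$. Integration by parts in $\xi$ therefore gives, for 2-forms,
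$$\|\Sigma f\|_1\le C_0\|f\|_0, \tag{4.4}$$
with $C_0$ depending only on $X$ and $\phi$.

An admissible form need not reproduce the generators of $K$, but it nearly does. Let $Y^\#$ be the vertical field of $Y\in\mathfrak k$, and put $u=\omega(Y^\#)-Y$. This function is bounded. Equivariance gives $D_\omega u=-\iota_{Y^\#}\Omega$, that is,
$$\hat\xi u+[\xi,u]=-\Omega(Y+u,\xi).$$
For $\xi\in\mathfrak p$ the map $\mathrm{ad}\,\xi$ is symmetric. A bounded solution of a scalar equation $\dot x+cx=e$ on $\mathbf R$ satisfies $|cx|\le\sup|e|$. Hence $\|[\xi,u]\|_0\le C\delta(|Y|+\|u\|_0)$. The centralizer of $\mathfrak p$ in $\mathfrak g$ is zero, so for small $\delta$
$$\|\omega(Y^\#)-Y\|_0\le C\delta|Y|. \tag{4.5}$$

**Lemma 4.1.** *There are $\delta_1,C_1>0$, depending only on $X$, with the following property. If $\omega$ is admissible and $\delta\le\delta_1$, there is an admissible $\omega'=\omega+a$ with $\|a\|_1\le C_1\delta$ and $\|\Omega'\|_1'\le\delta/2$. The last norm is the one defined by $\omega'$.*

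Take $P,Q,B$ from Lemma 3.2 with $\eta=1/(16C_0)$, and let $t$ be the kernel of $P$. For $p\in\mathcal F$ we use the Cartan decomposition to define
$$E_p:G\to\mathcal F,\qquad E_p(\exp\xi\cdot k)=(\Phi_\xi p)\,k,\qquad \xi\in\mathfrak p,\ k\in K.$$
By (4.3) and (4.5), $E_p^*\omega=\omega_G+O(\delta)$ on $B$. By (4.2), for $y\in B$ the differential of $p\mapsto E_p(y)$ is $\mathrm{Ad}(y^{-1})+O(\delta)$ in the frame $\omega$.

Regard $\Omega$ as a function with values in $W_2$, and put
$$f_p=\Omega\circ E_p,\qquad \beta(p)=(Pf_p)(e)=\int t(y)\,\Omega(E_py)\,dy.$$
On $B$ we have $\partial f_p=(\partial\Omega)\circ E_p+O(\delta^2)$. Up to $O(\delta^2)$, both $\partial\beta(p)\zeta$ and $\partial(Pf_p)(e)\zeta$ equal
$$\int t(y)\,\partial\Omega(E_py)\big(\mathrm{Ad}(y^{-1})\zeta\big)\,dy.$$
In particular $\|\beta\|_1=O(\delta)$.

For any form $f$, the expression of $D_\omega f$ in terms of $f$ and $\partial f$ is that of $Df$ on $G$, plus a term bilinear in $\Omega$ and $f$. Hence
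$$D_\omega\beta(p)=(DPf_p)(e)+O(\delta^2).$$
For the same reason the Bianchi identity gives $Df_p=O(\delta^2)$ on $B$. So the term $QDf_p$ is quadratic, as in the scheme of Gong and Webster [7] for CR vector bundles. Lemma 3.2 now yields
$$\|\Omega-D_\omega\beta\|_0\le\eta\delta+O(\delta^2). \tag{4.6}$$

Replace $\beta$ by $\int_{\hat K}k\,R_k^*\beta\,dk$. This averaging commutes with $D_\omega$, fixes $\Omega$, and does not increase norms. So we may assume that $\beta$ is equivariant. The curvature of $\omega-\beta$ is
$$\Omega^\beta=\Omega-D_\omega\beta+\tfrac12[\beta\wedge\beta],$$
and it also satisfies the bound (4.6).

We recover the derivative by smoothing. Put
$$a_\xi=U_\xi(\omega-\beta)-\omega,\qquad a=\int\phi(\xi)\,a_\xi\,d\xi,\qquad \omega'=\omega+a=\Sigma(\omega-\beta).$$
By (4.2), $\|a_\xi\|_1=O(\delta)$. So $\|a\|_1=O(\delta)$, and $\omega'$ is admissible. Since $e^{\mathrm{ad}\,\xi}$ is a constant automorphism of $\mathfrak g$, the curvature of $\omega+a_\xi$ is $U_\xi\Omega^\beta$. Averaging this identity gives
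$$\Omega'=\Sigma\Omega^\beta+\tfrac12[a\wedge a]-\tfrac12\int\phi(\xi)\,[a_\xi\wedge a_\xi]\,d\xi.$$
By (4.4) and (4.6),
$$\|\Omega'\|_1\le C_0\eta\delta+O(\delta^2)\le\delta/4$$
for small $\delta$. The norms defined by $\omega$ and $\omega'$ differ by a factor $1+O(\|a\|_1)$. This proves the lemma.

We apply it repeatedly, starting from $\omega_0$ with $\|\Omega_0\|_1\le\delta$. We obtain forms $\omega_j$ whose curvatures have norm at most $2^{-j}\delta$. The product of the factors $1+O(2^{-j}\delta)$ converges, so the norms defined by the $\omega_j$ are uniformly equivalent. Hence $\omega_j$ converges in $C^1$ to an equivariant form $\omega_\infty$ with
$$d\omega_\infty+\tfrac12[\omega_\infty\wedge\omega_\infty]=0,\qquad \|\omega_\infty-\omega_0\|_1=O(\delta).$$
By (4.5), $\omega_\infty(Y^\#)=Y$. So the $\mathfrak p$-part of $\omega_\infty$ vanishes on vertical vectors. It defines a $C^1$ metric $g_\infty$ on $M$, within a factor $1+O(\delta)$ of $g$.

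For a local section $s$ of $\mathcal F$, the Maurer–Cartan equation gives locally $s^*\omega_\infty=\psi^*\omega_G$, with $\psi$ a $C^2$ map into $G$. Then $x\mapsto\psi(x)K$ is a local isometry from $g_\infty$ to $X$. These charts define a smooth structure on $M$, which is $C^1$ compatible with the given one, and in which $g_\infty$ is locally symmetric.

By Whitney's theorem we can approximate the identity map, in the strong $C^1$ topology, by a smooth diffeomorphism between the two structures. The pull-back $g'$ of $g_\infty$ satisfies (0.2) if $\delta$ is small. This proves Theorem 0.1.

## 5. Quasi-isometries and the first examples

From now on $\epsilon$ is a deformation parameter, and our examples will be $O(\epsilon)$-pinched. We distinguish them from $X$ by their isometry groups.

Kleiner and Leeb [15, Theorem 1.1.3] proved that, for irreducible $X$ of rank at least two, every quasi-isometry of $X$ is at bounded distance from an isometry. The bound depends only on the quasi-isometry constants. The isometry is unique, since only the identity has bounded displacement.

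Let $\Psi:M\to X$ be a quasi-isometry, and let a connected Lie group $H$ act isometrically on $M$. Conjugating by $\Psi$ gives a homomorphism $\varphi:H\to\hat G$ with
$$d\big(\Psi(hx),\varphi(h)\Psi(x)\big)\le C\qquad(h\in H,\ x\in M). \tag{5.1}$$
If $h_i\to h$, the sequence $\varphi(h_i)$ is bounded, and by uniqueness each of its limit points is $\varphi(h)$. So $\varphi$ is continuous. Its kernel has bounded orbits by (5.1). We record this as follows.

**Lemma 5.1.** *There is a homomorphism of Lie groups $\varphi:H\to G$ satisfying (5.1). It is injective if $H$ acts properly on the complete manifold $M$ and has no nontrivial compact subgroup.*

**A)** Let $\mathfrak g=\mathfrak{sl}_3(\mathbf R)$. Our example is a Riemannian analogue of Moulton's non-Desarguesian plane.

Let $L=SL_2(\mathbf R)$ be the upper left block. Together with the matrices $\mathrm{diag}(e^t,e^t,e^{-2t})$, it has a totally geodesic orbit $H^2\times\mathbf R$ of codimension two. The normal exponential map gives
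$$X=B\times\mathbf R,\qquad B=L\times_{SO(2)}\mathbf R^2,\qquad g=g_B+f^2(dt+b)^2.$$
Here $g_B$, $f$ and $b$ are an $L$-invariant metric, function and 1-form on $B$.

Let $r$ be the radius in the plane bundle $B\to H^2$. Let $\psi$ be the invariant angular form, defined for $r>0$. Both $d\psi$ and the functions $\psi(\xi_B)$, where $\xi_B$ is the field generated by $\xi\in\mathfrak{sl}_2(\mathbf R)$, are pulled back from $H^2$. Hence they are smooth on $B$.

Take $\chi(r)$ equal to 1 near $r=0$ and to 0 for $r\ge1$. Then $d(\chi\psi)$ extends to a smooth closed form on the contractible manifold $B$. Write it as $da$, and put
$$g_\epsilon=g_B+f^2(dt+b+\epsilon a)^2.$$
This metric is complete, being an invariant metric on a principal bundle with complete base.

Where $r>0$ we have locally $\chi\psi-a=du$. The substitution $t'=t-\epsilon u$ then turns $dt+\epsilon a$ into $dt'+\epsilon\chi\psi$. This shows that $g_\epsilon$ is locally isometric to $X$ for $r>1$. It also shows that the complete smooth fields
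$$\xi_B+\epsilon(\chi\psi-a)(\xi_B)\,\partial_t \tag{5.2}$$
are Killing fields, with the same brackets as the $\xi_B$.

So the universal cover $\tilde L$ acts isometrically. By this action and translation in $t$, every point with $r\le1$ can be moved into a fixed compact set. Therefore $g_\epsilon$ is $O(\epsilon)$-pinched.

Let $\xi$ generate $\mathfrak{so}(2)$. Over its fixed point in $B$, the field (5.2) is a nonzero multiple of $\epsilon\,\partial_t$. So $\exp\mathbf R\xi\subset\tilde L$ has an unbounded orbit. But every homomorphism from $\tilde L$ to the linear group $G$ factors through $L$, and thus maps $\exp\mathbf R\xi$ to a compact group. By (5.1), $g_\epsilon$ is not quasi-isometric to $X$.

**B)** Let $\mathfrak g=\mathfrak{sl}_3(\mathbf H)$ or $\mathfrak e_{6(-26)}$. Let $\mathbf K$ be the quaternions or the octonions respectively, of dimension $d=4$ or $8$. We deform the bracket of the Iwasawa group, as Heber [10] does in rank one.

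The space $X$ is the group $AN$ with a left invariant metric. Here $\mathfrak n$ is the sum of three root spaces $\mathbf K$, and its bracket is given by $[(x,0,0),(0,y,0)]=(0,0,xy)$. Replace $xy$ by
$$xy+\epsilon\,\mathrm{Re}\,x\;\mathrm{Re}\,y,$$
keeping the action of $A$ and the inner product. The resulting group $AN_\epsilon$ is complete and $O(\epsilon)$-pinched.

Suppose it is quasi-isometric to $X$. Then Lemma 5.1 embeds its Lie algebra in $\mathfrak g$. By Lie's theorem the image of the derived algebra $\mathfrak n_\epsilon$ consists of nilpotent elements. It is therefore conjugate into $\mathfrak n$, and so $\mathfrak n_\epsilon\cong\mathfrak n$.

For $\lambda\in[\mathfrak n_\epsilon,\mathfrak n_\epsilon]^*=\mathbf K$, consider the skew form $\lambda\circ[\,,]$ on $\mathfrak n_\epsilon/[\mathfrak n_\epsilon,\mathfrak n_\epsilon]$. The bilinear form $\langle\lambda,xy\rangle$ has matrix $|\lambda|$ times an orthogonal matrix, and we have added a term of rank one. So the Pfaffian is
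$$\pm|\lambda|^{d-2}\big(|\lambda|^2+\epsilon(\mathrm{Re}\,\lambda)^2\big).$$
It has two distinct irreducible factors for $\epsilon>0$, and only one for $\epsilon=0$. Hence $\mathfrak n_\epsilon\not\cong\mathfrak n$, a contradiction.

## 6. Deformations in horospherical coordinates

In the five remaining cases we use a maximal parabolic subgroup. Let $H_0$ be its grading element and $\mathfrak n=\mathfrak n_1\oplus\mathfrak n_2$ its nilradical. Let $L$ be the noncompact simple factor of its Levi subgroup, and $Y$ the symmetric space of $L$. The last column of the table is explained below.

| $\mathfrak g$ | $Y$ | $\mathfrak n_1$ | $\mathfrak n_2$ | $\Xi_0$ |
|---|---|---|---|---|
| $\mathfrak{sl}_3(\mathbf C)$ | $H^3$ | $\mathbf C^2$ | $0$ | complex lines |
| $\mathfrak{so}_5(\mathbf C)$ | $H^3$ | $S^2\mathbf C^2$ | $0$ | null complex lines |
| $\mathfrak{so}(2,n)$ | $H^{n-1}$ | $\mathbf R^{1,n-1}$ | $0$ | null lines |
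| $\mathfrak g_{2(2)}$ | $H^2$ | $S^3\mathbf R^2$ | $\mathbf R$ | the twisted cubic |
| $\mathfrak{su}(2,n)$ | $\mathbf CH^{n-1}$ | $\mathbf C^{1,n-1}$ | $\mathbf R$ | null complex lines |

Let $\vartheta_1+\vartheta_2$ be the left Maurer–Cartan form of $N$. Then $X=N\times\mathbf R\times Y$, with
$$g=g_Y+c_1dt^2+e^{-2t}h_y(\vartheta_1,\vartheta_1)+c_2e^{-4t}\vartheta_2^2. \tag{6.1}$$
Here $c_1,c_2$ are positive constants, and $y\mapsto h_y$ is an $L$-equivariant family of inner products on $\mathfrak n_1$.

Let $\mathcal G$ be $GL_{\mathbf R}(\mathfrak n_1)$ if $\mathfrak n_2=0$, and the symplectic group of the bracket otherwise. It acts by automorphisms of $N$ which fix $\vartheta_2$.

By an *$\epsilon$-deformation* we mean a complete manifold $(Y',g')$ diffeomorphic to $Y$, together with a family $h'$ of inner products on $\mathfrak n_1$, subject to the following condition. At each point, after a local diffeomorphism and an element of $\mathcal G$, the 2-jet of $(g',h')$ is within $O(\epsilon)$ of that of $(g_Y,h)$ at the base point.

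Substituting $(g',h')$ in (6.1) gives an $O(\epsilon)$-pinched manifold $M$ diffeomorphic to $X$. It is complete for the same reason as in section 5A. The group $N\rtimes\exp\mathbf RH_0$ acts on it properly and isometrically.

Let $\Xi(h')$ be the set of images of the nonzero singular maps $\mathfrak n_1^*\to\mathfrak n_1$ which are limits of positive multiples of the $(h'_y)^{-1}$. For the model, $h_y^{-1}=l\,l^t$ when $y=l\cdot o$ with $l\in L$. By the Cartan decomposition of $L$, the set $\Xi_0=\Xi(h)$ is the orbit of the highest restricted weight space. This is the set listed in the table. It is a compact connected algebraic submanifold of a Grassmannian. It is parametrized analytically by $\partial Y$, the plane attached to $\zeta\in\partial Y$ being the limit obtained as $y\to\zeta$.

**Lemma 6.1.** *If $M$ is quasi-isometric to $X$, then $\ell\,\Xi(h')\subset\Xi_0$ for some $\ell\in GL_{\mathbf R}(\mathfrak n_1)$.*

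Lemma 5.1 gives an embedding $\varphi:\mathfrak n\rtimes\mathbf RH_0\to\mathfrak g$. Let $Z$ be the hyperbolic part in the Jordan decomposition of $\varphi(H_0)$. Let $\mathfrak g^{(j)}$ be the $j$-eigenspace of $\mathrm{ad}\,Z$. Then $\varphi(\mathfrak n_j)\subset\mathfrak g^{(j)}$, so $\dim\mathfrak g^{(1)}\ge\dim\mathfrak n_1$. Composing the quasi-isometry $\Psi$ with an isometry, we may assume that $Z$ lies in the closed positive chamber.

We now inspect the restricted roots which take the value 1 on $Z$. For $\mathfrak{sl}_3(\mathbf C)$, $\mathfrak{so}_5(\mathbf C)$ and $\mathfrak g_{2(2)}$ there must be two, three and four of them respectively. In the other two cases the roots $e_i$, $e_1\pm e_2$, $2e_i$ have multiplicities $n-2,1,0$ and $2n-4,2,1$. It follows that $Z=H_0$ up to an automorphism of $\mathfrak g$, with three possible exceptions.

- For $\mathfrak{sl}_3(\mathbf C)$, both simple roots equal 1 on $Z$, and $\dim\mathfrak g^{(1)}=4$.
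- For $\mathfrak{so}(2,n)$, $e_1(Z)=e_2(Z)=1$, and $\dim\mathfrak g^{(1)}=2n-4$.
- For $\mathfrak{su}(2,n)$, $e_1(Z)=e_2(Z)=1$, and $\dim\mathfrak g^{(1)}=4n-8$.

In each exceptional case there is a linear form $\lambda$ on $\mathfrak g^{(2)}$ which vanishes on $\varphi(\mathfrak n_2)$ and for which $\lambda\circ[\,,]$ is nondegenerate on $\mathfrak g^{(1)}$. In the first two cases any $\lambda\ne0$ will do. In the third, $\mathfrak g^{(1)}=\mathbf C^2\otimes\mathbf C^{n-2}$ and $\mathfrak g^{(2)}=\mathfrak u(2)$. We need $\det\lambda\neq0$, and every hyperplane contains such a $\lambda$. But then $\varphi(\mathfrak n_1)$ is an isotropic subspace of more than half the dimension, which is impossible.

So we may assume $Z=H_0$. Then $\varphi$ restricts to an automorphism of $N$, and we let $\ell$ be its action on $\mathfrak n_1=N/[N,N]$.

For a point $x=(n,t,y)$ of $M$, let $E(x,R)\subset\mathfrak n_1$ consist of the classes of those elements of $N$ which move $x$ by at most $R$. It contains the ball of radius $R$ for $e^{-2t}h'_y$. It is also contained in the ball of some radius $C(R)$. Indeed, $\vartheta_1$ is the differential of the map $N\to\mathfrak n_1$, and $e^{-2t}h'_y$ changes by a bounded factor along a path of length $R$. The same statements hold in $X$.

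By (5.1) there is a fixed $R$ with
$$\ell E(x,1)\subset E(\Psi x,R),\qquad E(\Psi x,1)\subset\ell E(x,R).$$
Hence each $\ell_*h'_y$ is within a fixed factor of a multiple of some $h_{y^*}$, $y^*\in Y$. Semidefinite forms which are within a fixed factor of each other have the same image. Passing to limits proves the lemma.

**A)** In the first four cases $Y$ is a real hyperbolic space, and we bend it in the manner of Thurston and Johnson–Millson [13].

Let $r$ be the signed distance from a totally geodesic hyperplane, and let $L_0\subset L$ be the connected stabilizer of the hyperplane. Let $\chi(r)$ be 0 for $r\le0$ and 1 for $r\ge1$. For an element $b$ of the Lie algebra of $\mathcal G$ which commutes with $L_0$, put
$$(Y',g')=(Y,g_Y),\qquad h'_y=\big(e^{\epsilon\chi(r)b}\big)_*h_y.$$
This family is $L_0$-equivariant, and $L_0$ is cocompact on $\{0\le r\le1\}$. So it is an $\epsilon$-deformation.

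The set $\Xi(h')$ contains an open part of $\Xi_0$ and an open part of $e^{\epsilon b}\Xi_0$. Suppose $M$ is quasi-isometric to $X$. By Lemma 6.1 and analyticity, both $\ell$ and $\ell e^{\epsilon b}$ map the closed manifold $\Xi_0$ into itself, and hence onto itself. So $e^{\epsilon b}\Xi_0=\Xi_0$. The following choices of $b$ violate this for every $\epsilon>0$.

- For $\mathfrak{sl}_3(\mathbf C)$ and $\mathfrak{so}_5(\mathbf C)$, the group $L_0$ acts as $SL_2(\mathbf R)$, and we take $b$ to be complex conjugation. If $v$ and $\bar v$ are independent, $e^{\epsilon b}(\mathbf Cv)$ is not a complex line.
- For $\mathfrak{so}(2,n)$, we take the projection onto the spacelike line fixed by $L_0$. Then $e^{\epsilon b}$ does not preserve the light cone.
- For $\mathfrak g_{2(2)}$, we take $b=\mathrm{diag}(1,0,0,-1)$ in a weight basis for $L_0$. It sends $[1:s:s^2:s^3]$ to $[e^\epsilon:s:s^2:e^{-\epsilon}s^3]$, which violates $x_0x_2=x_1^2$.

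**B)** For $\mathfrak{su}(2,n)$ we deform a Lagrangian cone instead. The construction comes from projective special Kähler geometry and the $c$-map [6], [5], but we shall prove what we need.

Write $z=(z_0,z')\in\mathbf C^n=\mathfrak n_1$, and let $J=\mathrm{diag}(1,-1,\dots,-1)$. The complexification of $\mathfrak n_1$ consists of the pairs $v=(z,w)$, the real points being those with $w=\bar z$. The group $\mathcal G$ preserves the forms
$$\sigma(v,\tilde v)=z^tJ\tilde w-w^tJ\tilde z,\qquad \langle v,v\rangle=\sigma(v,\bar v)=z^tJ\bar z-w^tJ\bar w.$$
Consider the complex Lagrangian cone
$$\mathcal L=\{v=(z,\epsilon J\nabla f(z)):\ |z'|<3|z_0|\},\qquad f=z_0^2\exp(z_1^2/z_0^2).$$
For small $\epsilon$, the Hermitian form has signature $(1,n-1)$ on each tangent space $T_v\mathcal L$. The map $u\mapsto u+\bar u$ identifies $T_v\mathcal L$ with $\mathfrak n_1$.

Let $Y'$ be the set of lines of $\mathcal L$ on which $\langle v,v\rangle>0$. In the chart $z_0=1$ it is a strictly convex domain close to the unit ball. Let $g'$ have the Kähler potential $-\log\langle v,v\rangle$, and put
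$$h'_v(u+\bar u,u+\bar u)=2\,\frac{|\langle u,v\rangle|^2}{\langle v,v\rangle}-\langle u,u\rangle,\qquad u\in T_v\mathcal L.$$
These definitions are natural under $\mathcal G$. For $\epsilon=0$ they give $(g_Y,h)$, after multiplication by constants which we suppress.

We check that this is an $\epsilon$-deformation. Fix $[v]\in Y'$. The Gram–Schmidt process gives an isometry of $T_v\mathcal L$ onto $\mathbf C^n\oplus0$. It extends by conjugation to an element $A=I+O(\epsilon)$ of $\mathcal G$.

Over $|z'|<2|z_0|$, the cone $A\mathcal L$ is the graph of $J\nabla f_1$. Here $f_1$ is holomorphic, homogeneous of degree two, and $O(\epsilon)$ on $z_0=1$. The vector $Av$ spans a line $\mathbf C(1,p)\oplus0$ with $\tau=1-|p|^2>0$. The Hessian of $f_1$ vanishes at $(1,p)$. By Euler's relation, $f_1$ vanishes there to third order.

Let $\gamma\in SU(1,n-1)$ be the transvection taking $0$ to $p$. For $|z'|\le1/2$ the usual formula for $\gamma$ gives
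$$\gamma(1,z')=\kappa\,(1,z''),\qquad |\kappa|\le2\tau^{-1/2},\qquad |z''-p|\le\tau^{1/2}.$$
Therefore
$$|f_1\circ\gamma\,(1,z')|\le C\epsilon\,\tau^{-1}\tau^{3/2}\le C\epsilon.$$
The cone $\gamma^{-1}A\mathcal L$ is the graph of $J\nabla(f_1\circ\gamma)$, and $[v]$ now lies over $z'=0$. By Cauchy's estimates, $(g',h')$ is $O(\epsilon)$-close to $(g_Y,h)$ in $C^2$ on $|z'|\le1/4$, uniformly in $v$. In particular, closed balls of a fixed radius in $Y'$ are compact. So $Y'$ is complete, and we have an $\epsilon$-deformation.

We also have $h'_v=A^*h_p$. As $[v]$ tends to a point of $\partial Y'$, the element $A$ converges and $|p|\to1$. So $\Xi(h')$ contains the plane $\{cv+\overline{cv}:c\in\mathbf C\}$ for each $[v]\in\partial Y'$.

Suppose $M$ is quasi-isometric to $X$. By Lemma 6.1, the nondegenerate real quadratic form $q(u)=(\ell u)^tJ\,\overline{\ell u}$ vanishes on all these planes. Extend $q$ to a complex quadratic form on $\mathbf C^{2n}$. The holomorphic function $z'\mapsto q(v)$ then vanishes on the real hypersurface $\partial Y'$, and hence identically.

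With $s=z_1$, the nonzero components of $v$ in the chart $z_0=1$ are constant multiples of the $n+2$ functions
$$1,\quad s,\quad z_2,\ \dots,\ z_{n-1},\quad (1-s^2)e^{s^2},\quad se^{s^2}.$$
Their pairwise products, squares included, are linearly independent, as one sees by grouping them according to the power of $e^{s^2}$. So $q$ vanishes on a subspace of $\mathbf C^{2n}$ of dimension $n+2$. This contradicts nondegeneracy, and completes the proof of Theorem 0.2.
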